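\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\dil}[1]{^{\uparrow #1}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{A Rice Theorem for minimal multidimensional Subshifts of Finite Type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study decision problems for subshifts of finite type (SFTs) in dimension $d>1$ under the promise
that the input is minimal. We prove that every nontrivial dynamical property that does not depend on
the unit of length is undecidable. This covers every nontrivial topological property of the tiling
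space. We also prove that factorization and conjugacy of minimal, uniquely ergodic SFTs are
universal among $\Sigma^0_1$ preorders and $\Sigma^0_1$ equivalence relations respectively.

\noindent\emph{Keywords:} Subshift of finite type, minimality, Rice theorem, conjugacy,
factorization, tiling spaces.
\end{abstract}

\section*{Introduction}

A subshift of finite type (SFT) consists of the colorings of $\ZZ^d$ that obey finitely many local
constraints. It is \emph{minimal} when it is nonempty and all its points contain the same finite
patterns. Minimal SFTs are the usual model for a quasicrystal enforced by matching rules. Throughout
the paper $d\geq 2$ is fixed.

Jeandel and Vanier~\cite{JV} showed that conjugacy of SFTs is $\Sigma^0_1$-complete and that
factorization is $\Sigma^0_3$-complete. Their reductions attach to an SFT a part that is present or
absent according to the behavior of a machine. The same mechanism underlies the Rice-like theorems
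of~\cite{DB,CV}. It is not available for minimal SFTs, which have no proper nonempty subsystem and
whose languages are decided by a single algorithm~\cite{BJ,Hoc}. One could therefore hope to
classify minimal SFTs, or at least to compute some of their geometric invariants. We show that both
are impossible.

The \emph{dilation} $X\dil{N}$ is the SFT obtained by drawing $X$ on cells of side $N$. As a system
of tilings of $\RR^d$, it is $X$ with another unit of length.

\begin{theorem}\label{thm:rice}
Let $I$ be a conjugacy invariant that some algorithm computes for all minimal SFTs. For any two
minimal SFTs $X,X'$, there are infinitely many $N$ such that $I(X\dil{N})=I(X'{}\dil{N})$.

In particular, every nontrivial property of minimal SFTs that is invariant under conjugacy and
dilation is undecidable, even under the promise that the input is minimal.
\end{theorem}

Thus one cannot decide whether a minimal SFT is periodic, uniquely ergodic or linearly repetitive,
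whether it has pure point spectrum, or any nontrivial property of its tiling space up to
homeomorphism. The next result is a minimal counterpart of the fixed-target theorem of~\cite{JV}.

\begin{theorem}\label{thm:fixed}
Fix a minimal SFT $X$ and an integer $q\geq2$. Given a minimal SFT $Y$, deciding whether $Y$ is
conjugate to $X\dil{N}$ for some power $N$ of $q$ is $\Sigma^0_1$-complete. In particular, if $X$ is
conjugate to $X\dil{q}$, then conjugacy to $X$ is $\Sigma^0_1$-complete among minimal SFTs.
\end{theorem}

Between minimal SFTs, factorization drops from $\Sigma^0_3$ to $\Sigma^0_1$. At that level it is as
complicated as a relation can be.

\begin{theorem}\label{thm:univ}
For every $\Sigma^0_1$ preorder $\succeq$ on $\NN$, there is a computable sequence $(Y_i)$ of
minimal, uniquely ergodic, aperiodic SFTs such that $Y_i$ factors onto $Y_j$ iff $i\succeq j$, and
$Y_i$ is conjugate to $Y_j$ iff $i\succeq j\succeq i$.
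\end{theorem}

A Rice theorem for tilings was asked for in~\cite{CD}, and one for dynamical properties of SFTs
in~\cite{CV}. The closest earlier result is due to Lafitte and Weiss~\cite{LW}, who proved the
undecidability of nontrivial zoom-invariant properties when the input is an arbitrary tile set.
Problems with one fixed subshift and an arbitrary input are studied in~\cite{CHP}. Jeandel and Vanier
asked whether conjugacy is decidable for subshifts with a recursive language. A negative answer can
be read off Salo's undecidability of conjugacy for reversible cellular automata~\cite{Salo}, by
passing to space-time subshifts; see also~\cite{JK}. Those subshifts have dense periodic points.
Theorems~\ref{thm:fixed} and~\ref{thm:univ} show that the answer remains negative for minimal SFTs.
In dimension one, by contrast, conjugacy of mixing SFTs has recently been announced to be
decidable~\cite{Mix}.

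Our construction uses two known devices: the self-simulating tilings with variable zoom of Durand,
Romashchenko and Shen~\cite{DRS}, and the slots with which Durand and Romashchenko enforce
minimality~\cite{DR}. We build from them a family of hierarchies that can acquire factor maps between
them at any level, and that can be stopped at any level in favor of prescribed SFTs. If they are never
stopped, they are minimal. This last point lets us apply the recursion theorem to an algorithm that
is only guaranteed to halt on minimal inputs.

Dilations cannot simply be removed from theorem~\ref{thm:rice}, since having a fixed point is
decidable~\cite{CV}. We do not know whether they can be removed for \emph{infinite} minimal SFTs.

Section~\ref{S:prelim} contains the definitions and section~\ref{S:constr} the construction.
Theorems~\ref{thm:rice} and~\ref{thm:fixed} are proved in section~\ref{S:conj}, and
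theorem~\ref{thm:univ} in section~\ref{S:fact}.

\section{Preliminary definitions}\label{S:prelim}

\subsection{Subshifts of finite type}

We write $e_1,\dots,e_d$ for the standard basis of $\ZZ^d$, and intervals are intervals of integers.
For a finite alphabet $\Sigma$, the shifts act on $\Sigma^{\ZZ^d}$ by $(\sigma^vx)_z=x_{z+v}$. A
\emph{subshift} is a closed invariant subset. It is an SFT if it is defined by finitely many
forbidden patterns, and these patterns are how it is given to an algorithm.

A \emph{rule} is a tuple $\tau=(\Sigma,E_1,\dots,E_d)$ with $E_r\subseteq\Sigma^2$. The elements of
$E_r$ are the \emph{allowed pairs} in direction $r$. A pattern $x$ over $\Sigma$ is \emph{admissible}
if $(x_z,x_{z+e_r})\in E_r$ whenever both cells are in its support, and $X_\tau$ is the SFT of
admissible configurations. By passing to higher blocks, one computes from any SFT a rule defining a
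conjugate SFT. An \emph{$m$-cube} is a pattern whose support is a translate of $[0,m)^d$. Its
\emph{corner} is the cell with the least coordinates.

A subshift is \emph{aperiodic} if no point is fixed by a nonzero shift. It is \emph{strictly
ergodic} if it is minimal and has a single invariant probability measure.

\subsection{Factorization, conjugacy and dilation}

A \emph{block map} is a continuous map between subshifts that commutes with the shifts. It is a
\emph{factor map} if it is onto and a \emph{conjugacy} if it is bijective. We write $X\cong Y$ for
conjugate subshifts.

For $N\geq1$ and a configuration $x$, define $x\dil{N}$ at the cell $Nz+p$, with $p\in[0,N)^d$, to
be $x_z$ if $p=0$ and a new symbol $\bar p$ otherwise. The \emph{dilation} $X\dil{N}$ consists of all
shifts of the $x\dil{N}$ with $x\in X$. If $X$ is an SFT, so is $X\dil N$, and it can be computed from
$X$ and $N$.

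We have $Y\cong X\dil{N}$ exactly when there is a continuous injection $H:X\to Y$ such that
\begin{equation}\label{eq:dil}
H\circ\sigma^v=\sigma^{Nv}\circ H\quad(v\in\ZZ^d),\qquad
Y=\bigsqcup_{p\in[0,N)^d}\sigma^pH(X).
\end{equation}
It follows that $(X\dil{N})\dil{N'}\cong X\dil{NN'}$. Factor maps and conjugacies pass to dilations.
Each of the properties finite, aperiodic, minimal and uniquely ergodic holds for $X$ iff it holds for
$X\dil{N}$.

The \emph{tiling space} $\Omega_X$ is the quotient of $X\times\RR^d$ by
$(x,t+v)\sim(\sigma^vx,t)$ for $v\in\ZZ^d$. The map $(x,t)\mapsto(x\dil{N},Nt)$ induces a
homeomorphism $\Omega_X\to\Omega_{X\dil{N}}$, which rescales the action of $\RR^d$ by $N$.

\subsection{Computability}

A set is $\Sigma^0_1$ if it is recursively enumerable, and $0'$ denotes the halting set. A problem
about minimal SFTs is \emph{$\Sigma^0_1$-complete} if it agrees with a $\Sigma^0_1$ set on minimal
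inputs, and $0'$ many-one reduces to it by a reduction that outputs only minimal SFTs. We use
Kleene's recursion theorem in the form: a Turing machine may be assumed to have access to its own
description~\cite{Rogers}.

We need two facts from~\cite{JV}, both consequences of compactness. Conjugacy of two given SFTs is
$\Sigma^0_1$. Given SFTs $X,Y$ and a local map $F$, the inclusion $F(X)\subseteq Y$ is $\Sigma^0_1$,
and hence so is the existence of a block map $X\to Y$.

\section{The construction}\label{S:constr}

Fix an integer $q\geq2$, and set
\[
T_k=q^{k^2},\qquad N_k=T_k^2,\qquad L_k=N_0N_1\cdots N_{k-1}.
\]

A \emph{script} is a Turing machine $M$ without input. While running it may print pairs $(i,j)$ of
natural numbers. We write $\succeq_M$ for the least preorder with $i\succeq_Mj$ for all printed
pairs. It may also halt, leaving a finite list of rules $\tau_0,\dots,\tau_{m-1}$. For $j\geq m$ we
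then let $\tau_j$ be the one-symbol rule of the one-point SFT. Malformed output is ignored. Numbers
are printed in unary and rules are written in full, so that within $k$ steps $M$ only prints numbers
less than $k$ and rules with at most $k$ symbols.

\begin{theorem}\label{thm:constr}
From a script $M$ one can compute an integer $k_0(M)$ and, uniformly in $i\in\NN$, SFTs $Y_{M,i}$
with the following properties.
\begin{itemize}
\item[(a)] If $M$ does not halt, every $Y_{M,i}$ is strictly ergodic and aperiodic. Moreover,
$Y_{M,i}$ factors onto $Y_{M,j}$ if $i\succeq_Mj$, and they are conjugate if
$i\succeq_Mj\succeq_Mi$.
\item[(b)] If $M$ halts in exactly $t$ steps, then
\[
Y_{M,i}\cong\Bigl(\prod_{j\,:\,i\succeq_Mj}X_{\tau_j}\Bigr)\dil{L_K},
\qquad K=\max(t,\,k_0(M),\,i+1).
\]
\end{itemize}
\end{theorem}

The proof occupies the rest of this section. We use the following notion of simulation.

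\begin{definition}
A rule $\rho$ \emph{simulates} a rule $\tau$ with zoom $N$ if there is a function from admissible
$2$-cubes of $\tau$ to $N$-cubes of $\rho$ with the following property. Filling each block
$Nz+[0,N)^d$ with the image of $x_{|z+\{0,1\}^d}$ turns admissible $m$-cubes $x$ into admissible
$(m-1)N$-cubes, and defines an injection $H:X_\tau\to X_\rho$ satisfying~\eqref{eq:dil}.
\end{definition}

\subsection{One track}

This subsection is a version of the basic simulation of~\cite{DRS}.

Fix a deterministic universal machine $U$ with polynomial overhead and one right-infinite tape. Its
input has two layers. The first holds a binary word $h=\langle\pi,\dots\rangle$, the \emph{header}.
The second holds words $s_0,\dots,s_d\in\{0,1\}^\ell$, written in parallel on the first $\ell$
cells. The machine runs the program $\pi$ on $(h,s_0,\dots,s_d)$. After halting it repeats its last
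configuration.

Let $\tau$ be a rule with alphabet contained in $\{0,1\}^\ell$. We say that $h$ \emph{checks $\tau$
in time $T$} if, for all $s_0,\dots,s_d\in\{0,1\}^\ell$, the machine $U$ halts in fewer than $T$ steps
and accepts iff $(s_0,s_r)\in E_r$ for $r=1,\dots,d$.

Let $T\geq8$ and $N=T^2$. For any word $h$ and any $\ell$ with $|h|,\ell<T$, we define a rule
$Q(h,\ell,T)$. Its symbols are pairs $(p,a)$ of a \emph{position} $p\in(\ZZ/N\ZZ)^d$ and a
\emph{letter} $a$. A step in direction $e_r$ must add $e_r$ to the position. Some positions have a
special role:
\begin{itemize}
\item the \emph{board} is $[0,T)^2\times\{0\}^{d-2}$;
\item the \emph{ports} are the positions $b(e_1+e_2)$ for $0\leq b<\ell$;
\item the \emph{$r$-wires} are the lines of direction $e_r$ through the ports. Each contains exactly
one port.
\end{itemize}
A letter is a tuple $(w_1,\dots,w_d,u,c)$, subject to the following conditions.
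\begin{itemize}
\item[(I)] On the first $\ell$ columns of the board, $u=(u_0,\dots,u_d)\in\{0,1\}^{d+1}$, and $u$ is
constant on each of these columns. Elsewhere $u$ is blank.
\item[(W)] The bit $w_r$ is $0$ off the $r$-wires. If $p$ is not a port, then
$w_r(p+e_r)=w_r(p)$. If $p$ is a port, then $w_r(p)=u_0(p)$ and $w_r(p+e_r)=u_r(p)$.
\item[(C)] Off the board $c$ is blank. In column $b$ and row $t$ of the board, $c$ is a triple
describing the tape cells $b-1,b,b+1$ of $U$ at time $t$, including the head and its state. A dummy
value stands for the cells $-1$ and $T$. Horizontal neighbors agree on their overlap. The middle entry
in row $t+1$ is obtained from the triple below it by the transition of $U$. In row $0$, the middle
entry consists of the $b$-th letter of $h$ (or a blank), the value of $u$, and the head in its initial
state iff $b=0$.
\item[(A)] No state other than the accepting one occurs in row $T-1$ of the board.
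\end{itemize}
Each condition concerns one symbol or two adjacent symbols, so this is a rule. The letters range
over a finite set $A$ that does not depend on $h,\ell,T$. Put
\begin{align*}
V&=\{p:\text{at least $d-1$ coordinates of $p$ lie in }[0,T)\},\\
W&=\{p:\text{at least $d-1$ coordinates of $p$ lie in }[-2,T)\}.
\end{align*}
The board and the wires lie in $V$, and a $3$-cube whose corner is not in $W$ misses $V$. We record
two properties.
\begin{itemize}
\item[(Q1)] Outside $V$ there is a single possible letter, the \emph{blank} one. Blank symbols at
consecutive positions outside $V$ form an allowed pair.
\item[(Q2)] In an admissible pattern, a symbol is determined by its $2d$ neighbors.
\end{itemize}
For (Q2), the bit $w_r(p)$ equals $w_r(p-e_r)$ at a port and $w_r(p+e_r)$ elsewhere. The value of $u$
is read from a vertical neighbor on the board, and that of $c$ from the horizontal neighbors.

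\begin{lemma}\label{lem:track}
If $h$ checks $\tau$ in time $T$, then $Q(h,\ell,T)$ simulates $\tau$ with zoom $N$.
\end{lemma}
\begin{proof}
Take a point with position $0$ at the origin. Let $x_z\in\{0,1\}^\ell$ be the word \emph{spelled} by
the bits $u_0$ at the ports of the block $Nz+[0,N)^d$. By (W), the bits $u_r$ at these ports spell
$x_{z+e_r}$. By (I) and (C), the board carries the run of $U$ on
$(h,x_z,x_{z+e_1},\dots,x_{z+e_d})$. So these $d+1$ words determine the whole block, and (A) holds iff
$(x_z,x_{z+e_r})\in E_r$ for all $r$.

Conversely, filling the blocks in this way from an admissible cube or configuration of $\tau$
satisfies all the conditions. The partition in~\eqref{eq:dil} is given by the position at the origin.
\end{proof}

\subsection{Slots}

The patterns seen near $V$ depend on the simulated point. Following~\cite{DR}, we display copies of
them in the blank part of every block.

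Let $Q$ be any rule whose symbols carry positions as above and which satisfies (Q1) and (Q2). Let
$B=\lfloor N/12\rfloor$. The \emph{sites} are the $B^d$ sets of positions
\[
(2T,\dots,2T)+6n+[0,5)^d,\qquad n\in[0,B)^d.
\]
No two sites are adjacent. The sites and their neighboring cells lie outside $V$, and a $3$-cube with
corner in $W$ meets no site. The \emph{frame} of a site is the complement of its central $3$-cube.

Suppose that some sites, called \emph{used}, have each been assigned a \emph{sample}, that is, an
admissible $3$-cube of $Q$ whose corner has its position in $W$. The \emph{picture} of a used site has
a new symbol $[p]$ at each position $p$ of the frame, and the sample in the center. The symbols of the
sample keep their own positions, which are therefore false.

We define a rule $R$. Its symbols are the frame symbols $[p]$, together with the symbols of $Q$ whose
position is not in a used site. A pair without a frame symbol is allowed iff it is allowed by $Q$. A
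pair with a frame symbol is allowed iff it occurs, in the same direction, in a picture surrounded by
the blank symbols with the correct positions.

Let $\Phi$ be the map on symbols that replaces the blank symbol at a position of a used site by the
corresponding symbol of the picture, and fixes all other symbols of $Q$.

\begin{lemma}\label{lem:slots}
The map $\Phi$ preserves admissibility and induces a conjugacy $X_Q\to X_R$. In particular, $R$
simulates every rule that $Q$ simulates, with the same zoom.

If moreover every $3$-cube that occurs in $X_Q$ with corner position in $W$ is a sample, then all
points of $X_R$ contain the same $3$-cubes.
\end{lemma}
\begin{proof}
By the definition of $R$, the map $\Phi$ sends allowed pairs to allowed pairs. We construct its
inverse on configurations.

Let $y\in X_R$. A frame symbol has exactly one allowed neighbor on each of its $2d$ sides, and a frame
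is connected. So one frame symbol forces its whole frame and all cells adjacent to that frame. By (Q2)
it also forces the central cell. Hence every frame symbol of $y$ lies in a complete picture, whose
outer neighbors are blank with the correct positions.

Two occurrences of pictures are equal or disjoint. Indeed, if two translates of $[0,5)^d$ meet, then
their frames meet: take a cell of the intersection whose first coordinate is extreme for one cube and
whose second coordinate is extreme for the other. The frame symbol in that cell determines the
occurrence.

Now replace every picture in $y$ by the blank symbols of its site, and call the result $\Psi(y)$. A
pair that touches a picture becomes a pair of blanks at consecutive positions outside $V$, and the
other pairs are unchanged. Thus $\Psi(y)\in X_Q$. Since $R$ contains no symbol of $Q$ positioned in a
used site, the cells of $\Psi(y)$ with such positions are exactly the replaced ones. So
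$\Phi\Psi(y)=y$. Clearly $\Psi\Phi$ is the identity as well.

For the last claim, consider a $3$-cube of $\Phi(y')$, where $y'\in X_Q$, and let $p$ be the position
of its corner in $y'$. If $p\in W$, the cube is unchanged by $\Phi$. It is then a sample, and so it
occurs in every point of $X_R$. If $p\notin W$, then $y'$ is blank on the cube. The cube then depends
only on $p$, and again it occurs in every point.
\end{proof}

\subsection{The hierarchy}

Fix a script $M$. Let $I_k(i)$ be the set of $j$ such that $i\succeq j$ in the preorder generated by
the pairs printed in the first $k$ steps. For $i<k$ we have
\[
i\in I_k(i)\subseteq[0,k),\qquad I_k(i)\subseteq I_{k+1}(i),\qquad
j\in I_k(i)\ \Rightarrow\ I_k(j)\subseteq I_k(i).
\]
For large $k$ and each $i<k$ we define a rule $R_{k,i}$. Its symbols are binary words of length
$\ell_k=(k+1)k^3$. Such a word is cut into fields of $k^3$ bits: a \emph{base field}, and fields
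numbered $0,\dots,k-1$. In a symbol of $R_{k,i}$, the numbered fields outside $I_k(i)$ are zero.

The definition uses the headers $h_{k,i}=\langle\pi,M,i,1^k\rangle$. For the moment $\pi$ is an
arbitrary word.

\paragraph{If $M$ halts within $k$ steps,} then $R_{k,i}$ is the product of the rules $\tau_j$ for
$j\in I_k(i)$. Field $j$ holds the symbol of $\tau_j$, and the base field is zero.

\paragraph{Otherwise,} we use several tracks. For $J\subseteq[0,k)$, let $Q_k(J)$ be the rule with
symbols $(p,(a_j)_{j\in J})$ and the following two conditions.
\begin{itemize}
\item For each $j\in J$, the track $(p,a_j)$ obeys $Q(h_{k+1,j},\ell_{k+1},T_k)$.
\item (\emph{Agreement.}) At port number $b$, tracks $j$ and $j'$ have the same bit $u_0$ whenever the
$b$-th bit of a word of length $\ell_{k+1}$ lies in the base field, or in a field whose number belongs
to $I_{k+1}(j)\cap I_{k+1}(j')$.
\end{itemize}
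These rules inherit (Q1) and (Q2) from their tracks.

The samples will be chosen for all tracks at once, so that they are compatible with forgetting tracks.
A \emph{candidate} consists of a direction $r$, a position $p$ whose coordinates other than the $r$-th
lie in $[-2,T_k)$, and a $k$-tuple of letters for each cell of $p+[0,3)^d$. The number of candidates
is
\[
d\,N_k\,(T_k+2)^{d-1}\,|A|^{3^dk}.
\]
For large $k$ this is at most the number $\lfloor N_k/12\rfloor^d$ of sites, because $d\geq2$ and
$T_k=q^{k^2}$. Number the candidates and the sites by mixed radix notation. Declare the $n$-th site
used iff the $n$-th candidate exists and is admissible for $Q_k([0,k))$.

We define $R_{k,i}$ by adding slots to $Q_k(I_k(i))$, where the sample of a used site is its candidate
restricted to the tracks in $I_k(i)$. The base field holds the position and a flag for frame symbols.
Field $j$ holds the letter of track $j$, and is zero in a frame symbol.

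\medskip
In both cases the following two properties are immediate from the definition.
\begin{itemize}
\item[(P1)] The rule $R_{k,i}$ depends on $i$ only through the set $I_k(i)$.
\item[(P2)] Let $\mathrm{pr}_{k,j}$ set to zero the numbered fields outside $I_k(j)$. If
$j\in I_k(i)$, then $\mathrm{pr}_{k,j}$ sends allowed pairs of $R_{k,i}$ to allowed pairs of
$R_{k,j}$.
\end{itemize}

\paragraph{Choice of $\pi$.} Consider the algorithm that receives
$(\langle\pi,M,i,1^k\rangle,s_0,\dots,s_d)$ and tests whether $(s_0,s_r)$ is an allowed pair of
$R_{k,i}$ in direction $r$, for every $r$. It rejects if $k$ is too small for the size requirements in
the definition. The algorithm has to run $M$ for $k+1$ steps, do arithmetic on numbers of $O(k^2)$
digits, decode and test a bounded number of candidates, and read letters of the words $h_{k+1,j}$. It
never executes $\pi$. So it runs in time polynomial in the length of its input, whatever $\pi$ is.

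From now on, $\pi$ is the program of this algorithm. For $j<k$, the numbers $|h_{k+1,j}|$ and
$\ell_{k+1}$, and the running time of $U$ on the header $h_{k+1,j}$ and words of length $\ell_{k+1}$,
are bounded by a fixed polynomial in $|M|+k$. We can therefore compute $k_0(M)$ such that, for all
$k\geq k_0(M)$, all the size requirements hold and
\begin{equation}\label{eq:check}
h_{k+1,j}\text{ checks }R_{k+1,j}\text{ in time }T_k\quad\text{for every }j<k.
\end{equation}
Write $X_{k,i}=X_{R_{k,i}}$. We set
\[
k_1=\max(k_0(M),\,i+1),\qquad Y_{M,i}=(X_{k_1,i})\dil{L_{k_1}}.
\]
This SFT is computable from $M$ and $i$.

\begin{lemma}\label{lem:step}
If $k\geq k_1$ and $M$ does not halt within $k$ steps, then $R_{k,i}$ simulates $R_{k+1,i}$ with zoom
$N_k$.
\end{lemma}
\begin{proof}
Take a point of $Q_k(I_k(i))$ with position $0$ at the origin. By~\eqref{eq:check} and
lemma~\ref{lem:track}, track $j$ spells a point $x^j\in X_{k+1,j}$ and is determined by it. Track $i$
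is present, and $I_{k+1}(j)\subseteq I_{k+1}(i)$. So agreement forces
$x^j=\mathrm{pr}_{k+1,j}(x^i)$.

Conversely, let $x$ be an admissible cube or configuration of $R_{k+1,i}$. By (P2) its projections are
admissible for the rules $R_{k+1,j}$, $j\in I_k(i)$, and the tracks built from them satisfy agreement.
Thus $Q_k(I_k(i))$ simulates $R_{k+1,i}$, and lemma~\ref{lem:slots} concludes.
\end{proof}

It follows that
\begin{equation}\label{eq:tower}
Y_{M,i}\cong(X_{k,i})\dil{L_k}
\end{equation}
for all $k\geq k_1$ if $M$ does not halt, and for $k_1\leq k\leq\max(k_1,t)$ if $M$ halts in $t$
steps. Taking $k=\max(k_1,t)$ proves part (b) of theorem~\ref{thm:constr}.

\subsection{Strict ergodicity}

We now assume that $M$ does not halt.

\begin{lemma}\label{lem:cubes}
For $k\geq k_1$, all points of $X_{k,i}$ contain the same $3$-cubes.
\end{lemma}
\begin{proof}
Take a $3$-cube with corner position in $W$, in a point of $Q_k(I_k(i))$ whose track $i$ spells $x$.
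By lemma~\ref{lem:slots}, it suffices to extend this cube to an admissible cube of $Q_k([0,k))$.

Fill each missing track $j$ according to (I), (W) and (C), so that it spells
$\mathrm{pr}_{k+1,j}(x)$. All tracks now spell projections of $x$, so agreement holds. The runs on the
new tracks may reject, but this only violates (A). If the cube does not meet the top row of a board,
we are done.

Otherwise it meets no bottom row, and the bottom row is the only place where $c$ is tied to the other
components of a letter. On each new track $j$ we may then replace the values of $c$ in the cube by
those of any accepting run with header $h_{k+1,j}$. Such a run exists because $R_{k+1,j}$ has an
admissible $3$-cube, namely the blank one at the positions $[T_{k+1},T_{k+1}+3)^d$.
\end{proof}

\begin{lemma}\label{lem:ergodic}
The SFT $X_{k_1,i}$ is nonempty, minimal, uniquely ergodic and aperiodic.
\end{lemma}
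\begin{proof}
Let $k>k_1$ and $L=L_k/L_{k_1}$. Let $H:X_{k,i}\to X_{k_1,i}$ be the composition of the maps given by
lemma~\ref{lem:step}. It satisfies~\eqref{eq:dil} with zoom $L$. Each step turns an $m$-cube into an
$(m-1)N$-cube, where $N$ is the zoom of that step. So a $3$-cube at level $k$ determines a cube at
level $k_1$ whose side is at least
\[
L\Bigl(2-\frac1{N_{k-1}}-\frac1{N_{k-1}N_{k-2}}-\cdots\Bigr)\geq\frac32L,
\]
where only the zooms of levels above $k_1$ appear. This cube is admissible if the $3$-cube is.

\emph{Nonempty.} Every $R_{k,i}$ has a blank admissible $3$-cube. So $R_{k_1,i}$ has arbitrarily large
admissible cubes, and compactness gives a point.

\emph{Aperiodic.} By~\eqref{eq:dil}, every period of a point lies in $L\ZZ^d$, and $L$ is arbitrarily
large.

\emph{Minimal.} Fix $n$ and take $k$ with $L\geq2n$. Every $y\in X_{k_1,i}$ is uniquely of the form
$\sigma^vH(x)$ with $v\in[0,L)^d$ and $x\in X_{k,i}$. Since $v+[0,n)^d\subseteq[0,3L/2)^d$,
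\begin{equation}\label{eq:local}
y_{|[0,n)^d}\text{ is a function of $v$ and }x_{|[0,3)^d}.
\end{equation}
Let $y'=\sigma^{v'}H(x')$ be any other point. By lemma~\ref{lem:cubes}, some $\sigma^zx'$ agrees with
$x$ on $[0,3)^d$. Then $\sigma^vH(\sigma^zx')$ is a shift of $y'$ that agrees with $y$ on $[0,n)^d$.

\emph{Uniquely ergodic.} Keep this notation, and let $p$ be the position of $\Psi(x)$ at the origin.
The sets on which $(v,p)$ is constant are shifts of one another. So $(v,p)$ is uniformly distributed
under every invariant measure. If $p\notin W$, then $x_{|[0,3)^d}$ depends only on $p$, and
by~\eqref{eq:local} the cube $y_{|[0,n)^d}$ depends only on $(v,p)$. Hence the masses that two
invariant measures give to an $n$-cube differ by at most
\[
\frac{|W|}{N_k^d}\leq d\Bigl(\frac{T_k+2}{T_k^2}\Bigr)^{d-1},
\]
which tends to $0$ as $k\to\infty$.
\end{proof}

\begin{proof}[Proof of theorem~\ref{thm:constr}(a)]
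The SFT $Y_{M,i}$ is a dilation of $X_{k_1,i}$, so it is strictly ergodic and aperiodic. If
$i\succeq_Mj$, then $j\in I_k(i)$ for large $k$, and (P2) gives a block map $X_{k,i}\to X_{k,j}$.
By~\eqref{eq:tower} it induces a block map $Y_{M,i}\to Y_{M,j}$, which is onto because $Y_{M,j}$ is
minimal. If also $j\succeq_Mi$, then $I_k(i)=I_k(j)$ for large $k$, and the two SFTs are conjugate by
(P1) and~\eqref{eq:tower}.
\end{proof}

For later use, fix a strictly ergodic aperiodic SFT $Z$, for instance $Y_{M,0}$ for a script that
loops.

\begin{remark}\label{rem:selfsim}
Minimal SFTs with $X\cong X\dil{q}$ for some $q\geq2$ exist in every dimension $d\geq2$;
compare~\cite{DR}. Take a single track, one large value of $T$, and all admissible candidates as
samples. Code the symbols on $O(\log T)$ bits, and let the header consist of $T$ in binary and the
program that tests the resulting rule. This header checks the rule in time polynomial in $\log T$, so
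the rule simulates itself with zoom $T^2$. The proofs of nonemptiness and minimality in
lemma~\ref{lem:ergodic} apply unchanged.
\end{remark}

\section{Conjugacy}\label{S:conj}

\subsection{Computable invariants}

A \emph{computable invariant} on a class $\mathcal C$ of SFTs is a partial computable function that
halts on every presentation of a member of $\mathcal C$, and takes equal values on conjugate members.
Nothing is required on other inputs. Theorem~\ref{thm:rice} is the case of minimal SFTs in the
following statement, which also applies to the class of strictly ergodic aperiodic SFTs.

\begin{theorem}\label{thm:general}
Let $\mathcal C$ be a class of SFTs that is closed under conjugacy and dilation and contains all
strictly ergodic aperiodic SFTs. Let $I$ be a computable invariant on $\mathcal C$, and let
$X,X'\in\mathcal C$. Then $I(X\dil{N})=I(X'{}\dil{N})$ for infinitely many powers $N$ of $q$. If $I$
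is also invariant under dilation, it is constant on $\mathcal C$.
\end{theorem}
\begin{proof}
Fix $n\geq2$. By the recursion theorem there is a script $M$ that prints no pair and does the
following.
\begin{enumerate}
\item It computes $a=I(Y_{M,0})$ and $b=I(Y_{M,1})$.
\item It waits until it has made at least $\max(n,k_0(M))$ steps.
\item It halts with rules for $(X,X')$ if $a=b$, and with rules for $(X,X)$ if $a\neq b$.
\end{enumerate}
If $M$ did not halt, both $Y_{M,0}$ and $Y_{M,1}$ would be in $\mathcal C$ by
theorem~\ref{thm:constr}(a). Step 1 would then terminate, and $M$ would halt. So $M$ halts, say in $t$
steps, and theorem~\ref{thm:constr}(b) applies to both indices with the same factor $N=L_t$.

If $a\neq b$, then $Y_{M,0}\cong X\dil{N}\cong Y_{M,1}$, which contradicts the invariance of $I$.
Hence $a=b$. Then $Y_{M,0}\cong X\dil{N}$ and $Y_{M,1}\cong X'{}\dil{N}$, so
$I(X\dil{N})=I(X'{}\dil{N})$. Since $t\geq n$, the factor $N$ can be made arbitrarily large.
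\end{proof}

\begin{corollary}
Given an SFT $Y$ that is promised to be minimal, the following are undecidable:
\begin{enumerate}
\item any topological property of $\Omega_Y$ that holds for some minimal SFT and fails for another;
\item for any fixed minimal SFT $X$, whether $\Omega_Y$ is homeomorphic to $\Omega_X$;
\item whether $Y$ is finite, whether it is uniquely ergodic, whether it is linearly repetitive, and
whether all its ergodic measures have pure point spectrum.
\end{enumerate}
\end{corollary}
\begin{proof}
All these properties are invariant under conjugacy and dilation, so we only have to see that those in
(2) and (3) are nontrivial. For (2), the tiling space of the one-point SFT is a torus and $\Omega_Z$
is not locally connected. So one of them is not homeomorphic to $\Omega_X$.

The one-point SFT has all the properties in (3), and $Z$ is infinite. By~\cite{DR}, every effectively
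closed minimal $\ZZ^{d-1}$-subshift, repeated along the last axis, is a factor of a minimal
$\ZZ^d$-SFT. Apply this to two effectively closed minimal $\ZZ$-subshifts, repeated along the other
axes. Oxtoby's example~\cite{Oxt} gives a minimal SFT with several invariant measures, which is
therefore not linearly repetitive~\cite{LP}. The Thue--Morse subshift gives a minimal SFT with an
ergodic measure whose spectrum is not pure point.
\end{proof}

\subsection{A fixed target}

\begin{proof}[Proof of theorem~\ref{thm:fixed}]
Say that $Y$ \emph{matches} $X$ if $Y\cong X\dil{N}$ for some power $N$ of $q$. This is a $\Sigma^0_1$
condition. Let $X'$ be the one-point SFT if $X$ is infinite, and let $X'=Z$ if $X$ is finite. No
dilation of $X'$ matches $X$.

By the recursion theorem we can compute from $n$ a script $M_n$ that prints no pair and runs two
searches in parallel. The first looks for a witness that $n\in0'$. The second looks for a witness that
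$Y_{M_n,0}$ matches $X$. As soon as one search succeeds, the script halts, with a rule for $X$ if it
was the first and with a rule for $X'$ if it was the second.

The second outcome is impossible: by theorem~\ref{thm:constr}(b), the SFT $Y_{M_n,0}$ would be
conjugate to a dilation of $X'$ and would match $X$. So if $n\in0'$, the script halts with $X$, and
$Y_{M_n,0}$ is minimal and matches $X$. If $n\notin0'$, the script does not halt. Then $Y_{M_n,0}$ is
minimal by theorem~\ref{thm:constr}(a), and it does not match $X$ because the second search never
succeeds.

Finally, if $X\cong X\dil{q}$, as in remark~\ref{rem:selfsim}, then $Y$ matches $X$ iff $Y\cong X$.
\end{proof}

\section{Factorization}\label{S:fact}

\subsection{Factorization of minimal SFTs is in $\Sigma^0_1$}

\begin{lemma}\label{lem:upper}
Given two minimal SFTs $X,Y$, deciding whether $X$ factors onto $Y$ is in $\Sigma^0_1$.
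\end{lemma}
\begin{proof}
The image of a block map $X\to Y$ is a nonempty subshift of $Y$, hence all of $Y$. So $X$ factors onto
$Y$ iff there is a block map $X\to Y$, which is a $\Sigma^0_1$ condition.
\end{proof}

\subsection{Factorization of minimal SFTs is universal}

Theorem~\ref{thm:constr} supplies the required factor maps. We exclude all others with the recursion
theorem, in the manner of the universality proofs for precomplete equivalence relations~\cite{BS}.

\begin{proof}[Proof of theorem~\ref{thm:univ}]
By the recursion theorem there is a script $M$ that alternates between two tasks. It prints all pairs
$(i,j)$ with $i\succeq j$. It also enumerates the pairs $(i,j)$ for which there is a block map
$Y_{M,i}\to Y_{M,j}$. When it finds such a pair, it tests whether the pair belongs to the preorder
generated by the pairs printed so far. If it does, $M$ continues. If it does not, $M$ halts without
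printing another pair, with a rule for $Z$ at index $j$ and the one-point rule at all other indices.

Suppose that $M$ halts because of $(i,j)$. Then $i\not\succeq_Mj$. By theorem~\ref{thm:constr}(b), the
SFT $Y_{M,i}$ is conjugate to a dilation of a point, and $Y_{M,j}$ to a dilation of $Z$. The block map
that was found sends a periodic point into an aperiodic SFT, which is impossible.

So $M$ does not halt, and $\succeq_M$ equals $\succeq$. Put $Y_i=Y_{M,i}$. By
theorem~\ref{thm:constr}(a), these SFTs are strictly ergodic and aperiodic, $Y_i$ factors onto $Y_j$
when $i\succeq j$, and $Y_i\cong Y_j$ when $i\succeq j\succeq i$.

Conversely, if there is a block map $Y_i\to Y_j$, then $M$ eventually finds the pair $(i,j)$. Since
$M$ does not halt at that moment, $i\succeq j$. A conjugacy gives block maps in both directions, so it
implies $i\succeq j\succeq i$.
\end{proof}

\begin{corollary}
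Among strictly ergodic aperiodic SFTs, conjugacy and factorization are $\Sigma^0_1$-complete. Every
$\Sigma^0_1$ equivalence relation is computably reducible to conjugacy of such SFTs, and every
countable partial order embeds in their factor order.
\end{corollary}
\begin{proof}
The upper bounds are given by~\cite{JV} and lemma~\ref{lem:upper}. Theorem~\ref{thm:univ} applies to
every $\Sigma^0_1$ equivalence relation. The one generated by the pairs $(0,n+1)$ with $n\in0'$ gives
hardness. For the last claim, apply the theorem to the clopen subsets of the Cantor space ordered by
inclusion. This order is computable and contains every countable partial order.
\end{proof}

\end{document}
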